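\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Hol}{\mathfrak{H}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\re}{\operatorname{Re}}

\title[Rigidity of self-similar IETs]{A complete description of the geometrically rigid self-similar interval exchange transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37E05, 37C15, 37E20, 37E35, 37D35}

\begin{document}

\begin{abstract}
An interval exchange transformation (IET) is rigid if every smooth generalized IET with zero boundary that is topologically conjugate to it is $C^1$-conjugate to it. We determine exactly which self-similar IETs are rigid, in every genus. The criterion involves the spectrum of the self-similarity matrix and the entropy of certain ground state subshifts. When the stretch factor has maximal degree, the IET is rigid if and only if the stretch factor is totally real. Rigidity can fail for hyperbolic periodic type, already on four intervals. In these examples the conjugacy is not H\"older, while its inverse has H\"older exponent as close to one as we wish.
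\end{abstract}

\maketitle

\section{Introduction}

By the theorems of Denjoy and Herman \cite{He}, a smooth circle diffeomorphism with a quadratic irrational rotation number is smoothly conjugate to a rotation. On surfaces of higher genus, circle diffeomorphisms are replaced by generalized interval exchange transformations (GIETs), and rotations by interval exchange transformations (IETs). The quadratic rotations correspond to self-similar IETs, which are the periodic points of Rauzy--Veech renormalization and arise as sections of pseudo-Anosov foliations.

Denjoy's theorem fails in this setting, even for affine interval exchange transformations (AIETs). Herman's theorem then becomes a question. We call an IET $T$ \emph{rigid} if, for every GIET of class $C^{2+\varepsilon}$ with zero boundary that is topologically conjugate to $T$, the conjugacy is a $C^1$-diffeomorphism. The boundary is a $C^1$-conjugacy invariant recalled in Section~\ref{sec:conj}. Marmi, Moussa and Yoccoz \cite{MMY12} conjectured that almost every IET is rigid, and Ghazouani and Ulcigrai \cite{GU23} proved this in genus two. The expected reason is that growth of the derivatives under renormalization should always create wandering intervals.

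The aim of this paper is to settle the rigidity problem for all self-similar IETs. Our starting point is the work of Fr\k{a}czek and Kotlewski \cite{FK}. They showed that conjugacies of AIETs with large central log-slopes are governed, in the limit, by a zero-temperature subshift of finite type. For an unstable log-slope, renormalization itself drives the temperature to zero. We show that the resulting ground states decide whether rigidity holds.

Let $T$ be a self-similar IET of genus $g$, with alphabet $\A$, substitution $\sigma$ and self-similarity matrix $M$. We always choose the period so that $M$ is positive. The Perron--Frobenius eigenvalue $\theta_1$ of $M$ is the \emph{stretch factor}. Let $H\subset\R^\A$ be the $2g$-dimensional space of vectors with zero boundary. If $v\in\R^\A$ is an eigenvector of $M$ with eigenvalue $\theta>1$, then by the contraction principle there is a unique $m\in\R^\A$ with
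\begin{equation}\label{eq:bellman}
\theta\,m_\alpha=\max_{i}\big(v_{\beta_0}+\dots+v_{\beta_{i-1}}+m_{\beta_i}\big),\qquad\text{where }\sigma(\alpha)=\beta_0\beta_1\ldots
\end{equation}
Draw an edge from $\alpha$ to $\beta_i$ for each $i$ attaining the maximum. We call the edge shift $X(v)$ of this graph the \emph{ground state subshift} of $v$. The main result is as follows.

\begin{theorem}\label{thm:main}
For a self-similar IET $T$ the following are equivalent:
\begin{enumerate}[(a)]
\item $T$ is rigid;
\item every AIET with zero boundary that is conjugate to $T$ is $C^1$-conjugate to $T$;
\item the following three conditions hold:
\begin{enumerate}[(R1)]
\item $M|_H$ has no eigenvalue of modulus one;
\item each eigenvalue of $M$ of modulus greater than one has a real power, so that we may choose the period to make them all positive;
\item for this period, $h_{top}(X(v))=0$ for every real eigenvector $v$ with eigenvalue greater than one.
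\end{enumerate}
\end{enumerate}
If these conditions hold, then any two $C^{2+\varepsilon}$ GIETs conjugate to $T$, with the same boundary and zero mean non-linearity, are $C^1$-conjugate to each other. If they fail, then (b) fails for AIETs with arbitrarily small log-slopes.
\end{theorem}

For hyperbolic periodic type, the criterion amounts to inspecting $2(g-1)$ finite graphs. For stretch factors of maximal degree it is purely arithmetic.

\begin{corollary}\label{cor:real}
If a self-similar IET is rigid, then its stretch factor is totally real. If the stretch factor has degree $2g$, then the converse also holds.
\end{corollary}

For instance, the self-similar IETs coming from the Arnoux--Yoccoz foliations \cite{AY} are not rigid for any $g\geq3$.

Our second theorem concerns the discrepancy between a conjugacy $h$ and its inverse found in \cite{FK}. Here $h\circ f=T\circ h$, and $\Hol$ denotes the supremal H\"older exponent.

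\begin{theorem}\label{thm:holder}
\begin{enumerate}[(1)]
\item Let $T$ be a self-similar IET satisfying (R1), and let $f$ be a $C^{2+\varepsilon}$ GIET with zero boundary conjugate to $T$. If $h$ is H\"older, then $h$ is a $C^1$-diffeomorphism.
\item For every $a<1$ there are a $4$-IET $T$ of hyperbolic periodic type and an AIET with zero boundary conjugate to $T$ such that $\Hol(h)=0$ and $\Hol(h^{-1})>a$.
\item There are a $4$-IET and an AIET with zero boundary conjugate to it such that $\Hol(h)=0$ and $h^{-1}$ is $a$-H\"older for every $a<1$.
\end{enumerate}
\end{theorem}

By (2), the words ``almost every'' in the theorem of Ghazouani and Ulcigrai cannot be replaced by any Diophantine condition that all IETs of hyperbolic periodic type satisfy. The examples are explicit and are computed by hand in the final section.

\section{GIETs, their boundary and the rigidity problem}\label{sec:conj}

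A GIET $f$ of class $C^r$ is a bijection of $I=[0,1)$ which is increasing on each of $d\geq2$ half-open intervals $(J_\alpha)_{\alpha\in\A}$ partitioning $I$, and whose branches extend to $C^r$-diffeomorphisms of the closures. We assume that its permutation $\pi$ is irreducible. Then $d=2g+\kappa-1$, where $g$ is the genus and $\kappa$ is the number of singularities of the suspension. If $\log Df=\omega_\alpha$ on each $J_\alpha$, then $f$ is an AIET with log-slope vector $\omega$. If $\omega=0$, it is an IET $T=(\pi,\lambda)$, whose intervals we denote by $I_\alpha$, with $\lambda_\alpha=|I_\alpha|$. Throughout, $\varepsilon\in(0,1]$ is arbitrary.

Rauzy--Veech induction assigns to $f$ a path in the Rauzy graph, its \emph{combinatorial rotation number}. If $f$ has the same rotation number as an infinitely renormalizable IET $T$, then there is a continuous non-decreasing surjection $h$ with $h\circ f=T\circ h$, see \cite{Yo}. We say that $f$ is \emph{conjugate} to $T$ if $h$ is injective. Let $\Aff(T,\omega)$ be the set of AIETs with the rotation number of $T$ and log-slope vector $\omega$. For uniquely ergodic $T$, this set is non-empty if and only if $\langle\omega,\lambda\rangle=0$, see \cite[Section 2.1]{MMY10}.

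The $2d$ endpoints of the intervals $J_\alpha$ are grouped into $\kappa$ cycles, one for each singularity. Let $\phi$ be a function which extends continuously to the closure of each $J_\alpha$. Its \emph{boundary} $\partial\phi\in\R^\kappa$ records, for each cycle, the sum of the values of $\phi$ at the right endpoints minus the sum at the left endpoints. We use the following facts from \cite[Section 3.1]{MMY12}, where vectors are identified with piecewise constant functions.
\begin{enumerate}[(B1)]
\item The coordinates of $\partial\phi$ add up to $\int_I D\phi$ when $\phi$ is piecewise $C^1$.
\item The kernel $H$ of $\partial$ on $\R^\A$ is a rational subspace of dimension $2g$.
\item Consider the sum of $\phi$ along first returns to an interval of the induction. It has the same boundary as $\phi$, up to a permutation of coordinates that depends only on the Rauzy path.
\end{enumerate}
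The \emph{boundary of $f$} is $\partial\log Df$, and its \emph{mean non-linearity} is $\int_I D\log Df$. By (B1), zero boundary implies zero mean non-linearity. We also use the following form of the Gottschalk--Hedlund theorem, see \cite[Section 3]{MMY12}. If $T$ is an IET with no connection, and $\phi$ as above has uniformly bounded Birkhoff sums, then $\phi=\psi\circ T-\psi$ for some $\psi\in C^0([0,1])$.

Let us recall what was known for self-similar $T$. Camelier and Gutierrez \cite{CG} showed that stable log-slope vectors give conjugate AIETs. Bressaud, Bufetov and Hubert \cite{BBH} proved the same for eigenvalues of modulus one, and the necessity of (R1) is essentially their result. Berk, Fr\k{a}czek, Kotlewski and Trujillo \cite{BFKT} studied the regularity of $h$ and $h^{-1}$ for hyperbolic periodic type. In particular, they showed that $h$ is not H\"older when $\omega$ is unstable.

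For unstable $\omega$, the earlier results we know of produce wandering intervals. Bressaud, Hubert and Maass \cite{BHM} treated real eigenvalues Galois conjugate to $\theta_1$. Cobo, Guti\'errez-Romo and Maass \cite{CGM1,CGM2} treated almost every eigenvector of a non-real eigenvalue, under a unique representation hypothesis. We will construct unstable AIETs without wandering intervals, both for real and for non-real eigenvalues.

For non-linear maps, the local $C^1$-conjugacy class was described by Ghazouani \cite{Gh} and, for analytic maps, by Goncharuk, Gorbovickis and Yampolsky \cite{GGY}. Ghazouani and Ulcigrai \cite{GU23} introduced affine shadows and reduced global rigidity to a problem on wandering intervals; see also \cite{GU25}, and \cite{BT} for non-zero boundary. Section~\ref{sec:rigid} follows their strategy, and the sufficiency part of Corollary~\ref{cor:real} is what one expects from combining \cite{GU23} with \cite{BHM}. What is new is the necessity of (R2) and (R3), and the fact that there are no further obstructions.

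\section{Self-similar IETs and corresponding GIETs}\label{sec:selfsim}

An IET $T=(\pi,\lambda)$ is \emph{self-similar} if its rotation number is periodic. It is then uniquely ergodic and has no connection. Let $I^{(n)}$ be the interval of induction after $n$ periods, with exchanged subintervals $I^{(n)}_\alpha$. The word $\sigma(\alpha)$ is the itinerary of $I^{(1)}_\alpha$ until its first return to $I^{(1)}$, and $M_{\alpha\beta}$ is the number of occurrences of $\beta$ in $\sigma(\alpha)$. The vector $\lambda$ is a left eigenvector of $M$ for $\theta_1$, and $|I^{(n)}_\alpha|=\theta_1^{-n}\lambda_\alpha$.

By (B3), $M$ preserves $H$ and has finite order on $\R^\A/H$. Hence every eigenvector whose eigenvalue has modulus different from one lies in $H\otimes\C$. Moreover, $M|_H$ is symplectic \cite{Yo}. If its eigenvalues are real and have pairwise distinct moduli, then $T$ is of \emph{hyperbolic periodic type}.

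Let $\Sigma=\{(\alpha,i)\mid\alpha\in\A,\ 0\leq i<|\sigma(\alpha)|\}$. Write $\sigma(\alpha)=\beta_0\beta_1\ldots$. We regard $e=(\alpha,i)\in\Sigma$ as an edge from $s(e)=\alpha$ to $r(e)=\beta_i$, and we let $p(e)\in\mathbb Z_{\geq0}^\A$ count the letters of $\beta_0\ldots\beta_{i-1}$. A \emph{path} is a finite or infinite sequence $e_0e_1\ldots$ with $s(e_k)=r(e_{k+1})$. The \emph{top} of a path $\mathbf e=e_0\ldots e_{n-1}$ is $s(e_{n-1})$.

The paths of length $n$ with top $\alpha$ label the levels $I(\mathbf e)$ of the Rokhlin tower over $I^{(n)}_\alpha$, which we call \emph{levels of order $n$}. We have $I(\mathbf e e_n)\subset I(\mathbf e)\subset I_{r(e_0)}$. The Birkhoff sum of $\omega\in\R^\A$ from the base of the tower up to $I(\mathbf e)$ is
\[
S_\omega(\mathbf e)=\sum_{0\leq k<n}\langle M^k\omega,p(e_k)\rangle .
\]

Let $f$ be a $C^2$ GIET with the rotation number of $T$. It has the same tower structure, with intervals $J^{(n)}$, $J^{(n)}_\alpha$ and levels $J(\mathbf e)$, which $h$ maps onto those of $T$. Thus $f$ is conjugate to $T$ if and only if the maximal length of a level of order $n$ tends to zero.

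Let $f_n$ be the first return map to $J^{(n)}$. Let $\omega_n\in\R^\A$ list the values of $\log Df_n$ at the left endpoints of the intervals $J^{(n)}_\alpha$, and put $V_n=\int_{J^{(n)}}|D\log Df_n|$. The levels are disjoint, so $V_n$ is non-increasing, and the iterates of $f$ along a tower have distortion at most $e^{V_0}$. The chain rule gives
\begin{gather}
\log Df_n=\omega_n+O(V_n),\qquad \omega_{n+1}=M\omega_n+O(V_n),\label{eq:rec}\\
\log|J(\mathbf e)|=\log|J^{(n)}_\alpha|+\sum_{0\leq k<n}\langle\omega_k,p(e_k)\rangle+O(n),\label{eq:length}
\end{gather}
where $\mathbf e$ has length $n$ and top $\alpha$. For an AIET we have $\omega_n=M^n\omega$, and there are no error terms.

If $h$ is a $C^1$-diffeomorphism, then $\log Df_n=\log Dh-\log Dh\circ f_n$ tends to zero uniformly. Therefore:
\begin{equation}\label{eq:obstr}
\text{if $M^n\omega\not\to0$, then no $f\in\Aff(T,\omega)$ is $C^1$-conjugate to $T$.}
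\end{equation}

\begin{lemma}\label{lem:geom}
Suppose that $(\omega_n)$ is bounded. Then there is $c>0$ such that $|J^{(n)}_\alpha|\geq c|J^{(n)}|$ for all $n$ and $\alpha$, and
\[
c\leq|J(\mathbf e e_n)|/|J(\mathbf e)|\leq1-c
\]
for all paths $\mathbf e e_n$. In particular, $f$ is conjugate to $T$.
\end{lemma}

\begin{proof}
The interval $J^{(n)}_\beta$ is the union of the intervals $f_n^iJ^{(n+1)}_\alpha$ over the edges $(\alpha,i)$ ending at $\beta$. Each has length comparable to $|J^{(n+1)}_\alpha|$, and every $\alpha$ occurs because $M$ is positive. Hence $|J^{(n)}_\beta|\asymp|J^{(n+1)}|$ for all $\beta$ and $n$. This gives the first claim, and also $|J^{(n+1)}_\alpha|\asymp|J^{(n)}_\beta|$. Bounded distortion carries the last estimate up the towers, which gives the lower bound on the ratio. The upper bound follows because each level contains at least two levels of the next order.
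\end{proof}

\section{Ground states and frozen AIETs}\label{sec:ground}

Let $w\in\C^\A\setminus\{0\}$ satisfy $Mw=\zeta w$ with $|\zeta|>1$. Put $w(e)=\sum_\beta p(e)_\beta w_\beta$ and $\omega_z=\re(zw)$ for $z\in\C$. A \emph{descent} from $\alpha$ is a sequence of edges $y=y_1y_2\ldots$ with $s(y_1)=\alpha$ and $s(y_{j+1})=r(y_j)$. Define
\[
P(y)=\sum_{j\geq1}\zeta^{-j}w(y_j),\quad \mathcal K_\alpha=\{P(y)\mid s(y_1)=\alpha\},\quad m_\alpha(z)=\max_{P\in\mathcal K_\alpha}\re(zP).
\]
The compact sets $\mathcal K_\alpha$ are the fractals used in \cite{CGM1}, and are related to the limit shapes of \cite{MMY10}. The \emph{defect} of an edge is
\[
\delta(e,z)=m_{s(e)}(\zeta z)-\re(z\,w(e))-m_{r(e)}(z).
\]
It is continuous and positively homogeneous in $z$. Splitting off the first edge of a descent shows that $\delta\geq0$, and that for each $\alpha$ and $z$ some edge starting at $\alpha$ has zero defect. For a path $\mathbf e$ of length $n$ with top $\alpha$, telescoping gives
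\begin{equation}\label{eq:tele}
S_{\omega_z}(\mathbf e)=m_\alpha(\zeta^nz)-m_{r(e_0)}(z)-\sum_{0\leq k<n}\delta(e_k,\zeta^kz).
\end{equation}

In the rest of this section $w=v$ is real and $\zeta=\theta>1$. Then $m_\alpha=m_\alpha(1)$ solves \eqref{eq:bellman}, which is a discounted Bellman equation, as in ergodic optimization \cite{Je}. We write $\delta(e)=\delta(e,1)$ and call $e$ \emph{tight} if $\delta(e)=0$. Let $Q$ be the adjacency matrix of the tight edges and let $\rho\geq1$ be its spectral radius, so that $h_{top}(X(v))=\log\rho$.

Some edge is not tight. Otherwise \eqref{eq:tele}, applied to the bases of the towers, would show that $\theta^nm_\alpha$ is bounded. Then $m=0$, so $S_v$ would vanish on all paths, forcing $v=0$. Consequently $\rho<\theta_1$. Let $\delta_0$ be the least positive defect.

The next lemma is the mechanism behind the theorem of \cite{BHM}.

\begin{lemma}\label{lem:zero}
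If $\langle v,p\rangle\neq0$ for all non-zero $p\in\mathbb Z_{\geq0}^\A$, then $h_{top}(X(v))=0$.
\end{lemma}

\begin{proof}
Take two distinct tight paths with the same length, the same top and the same $r(e_0)$. By \eqref{eq:tele} they have the same value of $S_v$. The difference of these values is $\pm\langle v,p\rangle$, where $p\neq0$ counts the letters between the two levels. This is impossible, so there are at most $d^2$ tight paths of each length.
\end{proof}

In the opposite case we obtain a conjugacy. The formula for $\Hol(h^{-1})$ has the same form as the limit in \cite[Theorem 1.1]{FK}, but here it holds exactly for every $t$.

\begin{proposition}\label{prop:frozen}
Suppose that $h_{top}(X(v))>0$. Then for every $t>0$ there is $f\in\Aff(T,tv)$ conjugate to $T$, with
\[
\Hol(h)=0\quad\text{and}\quad\Hol(h^{-1})=\frac{h_{top}(X(v))}{\log\theta_1}\in(0,1).
\]
\end{proposition}

\begin{proof}
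As in \cite{CG}, we construct a conformal measure and conjugate $T$ by its distribution function. Define matrices $Q_n$ by
\[
(Q_n)_{\alpha\beta}=\sum_{s(e)=\alpha,\ r(e)=\beta}\exp(-t\theta^n\delta(e)).
\]
They have positive entries, and entrywise $Q\leq Q_n\leq M$ and $Q_n-Q\leq e^{-t\delta_0\theta^n}M$. Choose a non-zero row vector $u\geq0$ with $uQ=\rho u$. For $N\geq n$ put $u_{n,N}=\rho^{-N}uQ_{N-1}\cdots Q_n$, so that $u_{n,n}=\rho^{-n}u$. Then
\[
u_{n,N+1}-u_{n,N}=\rho^{-N-1}u\,(Q_N-Q)\,Q_{N-1}\cdots Q_n
\]
is non-negative and has norm at most $C^{N+1}e^{-t\delta_0\theta^N}$. Hence $u_n=\lim_Nu_{n,N}$ exists, and
\[
u_n=u_{n+1}Q_n,\qquad u_n\geq\rho^{-n}u,\qquad\|u_n\|\leq C\rho^{-n}.
\]
In particular, all the coordinates of $u_n$ are positive. To a path $\mathbf e$ of length $n$ with top $\alpha$ we give the mass
\begin{equation}\label{eq:mass}
\exp\Big(-tm_{r(e_0)}-t\sum_{k<n}\theta^k\delta(e_k)\Big)u_n(\alpha)=\exp\big(S_{tv}(\mathbf e)-t\theta^nm_\alpha\big)u_n(\alpha),
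\end{equation}
where the equality is \eqref{eq:tele}. Since $u_n=u_{n+1}Q_n$, these masses define a measure on infinite paths, which we normalize by rescaling $u$. The masses are at most $C\rho^{-n}$ and $\rho>1$, so there are no atoms. The natural map from infinite paths to $[0,1]$ is at most two-to-one. We thus obtain a non-atomic probability measure $\nu$ of full support such that $\nu(I(\mathbf e))$ is given by \eqref{eq:mass}.

If a level $B\subset I_\beta$ is not the last one of its tower, then the right-hand side of \eqref{eq:mass} shows that $\nu(TB)=e^{tv_\beta}\nu(B)$. Any interval $B\subset I_\beta$ is a union of such levels of order $n$, up to at most $d+2$ levels or parts of levels. These and their images have measure tending to zero, so the same identity holds for $B$. Define $h^{-1}(x)=\nu([0,x))$. Then $h$ is a homeomorphism and $f=h^{-1}\circ T\circ h$ belongs to $\Aff(T,tv)$.

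Levels of order $n$ have length $\asymp\theta_1^{-n}$. An interval of length $\asymp\theta_1^{-n}$ therefore meets boundedly many of them, and has measure at most $C\rho^{-n}$. A tight path whose top $\alpha$ satisfies $u(\alpha)>0$ has mass at least $C^{-1}\rho^{-n}$. This gives $\Hol(h^{-1})=\log\rho/\log\theta_1$. Finally, if $e_{n-1}$ is not tight, then $|J(\mathbf e)|=\nu(I(\mathbf e))\leq Ce^{-t\delta_0\theta^{n-1}}$, whereas $|h(J(\mathbf e))|\asymp\theta_1^{-n}$. So $h$ is not H\"older.
\end{proof}

\section{Non-real eigenvalues}\label{sec:complex}

We keep the notation from the beginning of Section~\ref{sec:ground}, and assume now that no power of $\zeta$ is real. Then $\langle\omega_z,\lambda\rangle=0$, so $\Aff(T,\omega_z)$ is non-empty. The main theorem of \cite{CGM1} gives wandering intervals for almost every $z$, under the hypothesis mentioned earlier. In the sense of category the opposite is true, with no further hypothesis.

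\begin{theorem}\label{thm:complex}
For a residual set of $z\in\C$, every $f\in\Aff(T,\omega_z)$ is conjugate to $T$.
\end{theorem}

Call a finite or infinite path $e_0e_1\ldots$ \emph{$z$-strict} if, for each $k$, every edge $e\neq e_k$ with $s(e)=s(e_k)$ satisfies $\delta(e,\zeta^kz)\geq1$. In that case $\delta(e_k,\zeta^kz)=0$. Let $F$ be the set of $z$ for which an infinite $z$-strict path exists. By compactness, $F$ is closed.

\begin{lemma}\label{lem:strict}
If some $f\in\Aff(T,\omega_z)$ is not conjugate to $T$, then $\zeta^Nz\in F$ for some $N\geq0$.
\end{lemma}

\begin{proof}
By K\"onig's lemma, there are $b>0$ and an infinite path with $|J(e_0\ldots e_{n-1})|\geq b$ for all $n$. Call $k$ bad if there is $e'_k\neq e_k$ with $s(e'_k)=s(e_k)$ and $\delta(e'_k,\zeta^kz)<1$. For bad $k$, complete $e'_k$ to a path $e'_0\ldots e'_k$ with $\delta(e'_j,\zeta^jz)=0$ for $j<k$. By \eqref{eq:length} and \eqref{eq:tele}, for $n>k$ we have
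\[
|J(e'_0\ldots e'_ke_{k+1}\ldots e_{n-1})|\geq b\exp\big(-1-2\max_\beta|m_\beta(z)|\big).
\]
For different bad $k<n$ these are different levels of order $n$, and their total length is at most one. So there are only finitely many bad indices. If $N$ exceeds all of them, then $e_Ne_{N+1}\ldots$ is $\zeta^Nz$-strict.
\end{proof}

The next lemma says that the convex hulls of the sets $\mathcal K_\alpha$ have no corners. Compare \cite{SW} for convex hulls of self-affine sets.

\begin{lemma}\label{lem:corner}
No infinite path satisfies $\delta(e_k,\zeta^kz)=0$ for all $k$ and all $z$ in a disc $D$.
\end{lemma}

\begin{proof}
For a descent $y$ from $\alpha$ we have $m_\alpha(z)-\re(zP(y))=\sum_{j\geq1}\delta(y_j,\zeta^{-j}z)$. Hence the closed convex cone
\[
\mathcal N(y)=\{z\mid\re(zP(y))=m_\alpha(z)\}
\]
consists of those $z$ for which all these defects vanish. It follows that $\mathcal N(y_2y_3\ldots)\supset\zeta^{-1}\mathcal N(y)$. The cone $\mathcal N(y)$ depends only on $\alpha$ and $P(y)$, and for fixed $\alpha$ different points give cones with disjoint interiors. So, for any $a>0$, only finitely many of these cones contain a sector of angle $a$.

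Suppose that a path as in the statement exists. Pass to a subsequence of $n$ along which $(\zeta/|\zeta|)^n\to\xi$ and $e_{n-j}\to y_j$ for each $j\geq1$. Then $y$ is a descent and $\xi D\subset\mathcal N(y)$. The cones of all the shifts of $y$ contain sectors of one fixed angle, so two of them coincide. This gives a cone $\mathcal N$ with non-empty interior such that $\zeta^{-k}\mathcal N\subset\mathcal N$ for some $k\geq1$. The argument of $\zeta$ is an irrational multiple of $\pi$, so $\mathcal N=\C$.

Hence some $\mathcal K_\beta$ is a single point. This point is $0$, since edges of the form $(\alpha,0)$ have $w(e)=0$. But $\mathcal K_\beta$ contains $\zeta^{-2}$ times the sum of $w$ over any proper prefix of $\sigma^2(\beta)$. Every letter occurs in $\sigma^2(\beta)$ before the last position, so $w=0$, a contradiction.
\end{proof}

It remains to show that $F$ has empty interior. The difficulty is that several strict paths may coexist and replace one another as $z$ moves. We deal with this by passing through a bottleneck of minimal size.

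\begin{proof}[Proof of Theorem~\ref{thm:complex}]
By Lemma~\ref{lem:strict} and Baire's theorem, it suffices to prove that $F$ contains no disc.

\emph{Step 1: the bottleneck.} For $\alpha\in\A$, let $\Pi_z(\alpha)=r(e)$, where $e$ is the first edge starting at $\alpha$ with $\delta(e,z)=0$. For $j<n$ put
\[
\Pi_{j,n}(z)=\Pi_{\zeta^jz}\circ\Pi_{\zeta^{j+1}z}\circ\dots\circ\Pi_{\zeta^{n-1}z}:\A\to\A,
\]
so that $\Pi_{j,n}(z)=\Pi_{0,n-j}(\zeta^jz)$. The map $z\mapsto\Pi_{0,\ell}(z)$ takes finitely many values, and its level sets are finite Boolean combinations of closed sets. It is therefore locally constant on a dense open set.

Among all $\ell\geq1$ and all points near which $\Pi_{0,\ell}$ is constant, choose a pair for which the image $R\subset\A$ of $\Pi_{0,\ell}$ has the least cardinality. By homogeneity, $\Pi_{0,\ell}$ has image $R$ throughout an open sector $O$. By minimality:
\begin{itemize}
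\item[$(*)$] for any $j<n$, the image of $\Pi_{j,n}(z)$ has at least $\#R$ elements for a dense set of $z$.
\end{itemize}

Suppose that $F$ contains an open disc $U$. After shrinking $U$, the irrationality of the rotation gives an infinite set $\mathcal L$ of positive integers, with gaps at least $\ell$, such that $\zeta^nU\subset O$ for $n\in\mathcal L$. Thus $\Pi_{n,n+\ell}(z)$ has image $R$ for all $z\in U$ and $n\in\mathcal L$.

\emph{Step 2: strict paths through the bottleneck.} For $z\in U$ and $n\in\mathcal L$, let $L_n(z)$ be the set of $\alpha\in R$ which are tops of $z$-strict paths of length $n$. Each edge $e_k$ of a $z$-strict path is the only edge from $s(e_k)$ with zero defect at $\zeta^kz$. So strict paths follow the maps $\Pi$. For a finite strict path this remains true when $z$ is replaced by any nearby $z'$. We obtain three properties.

First, $L_n(z)\neq\emptyset$. Indeed, for an infinite $z$-strict path, the vertex $s(e_{n-1})$ lies in the image of $\Pi_{n,n+\ell}(z)$, which is $R$.

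Second, for $j<n$ in $\mathcal L$, the map $\Pi_{j,n}(z)$ sends $L_n(z)$ injectively into $L_j(z)$. Its image lies in $R$ because $n\geq j+\ell$, and an initial part of a strict path is strict. Suppose that two elements of $L_n(z)$ had the same image. Then they would have the same image under $\Pi_{j,n}(z')$ for all $z'$ near $z$. The image of $\Pi_{j,n+\ell}(z')$, which is $\Pi_{j,n}(z')(R)$, would then have fewer than $\#R$ elements for all these $z'$. This contradicts $(*)$.

Third, the set of $z$ for which a given path is $z$-strict is closed, and these sets are disjoint for different paths with the same length and top. In particular, $L_n(z')\subset L_n(z)$ for $z'$ near $z$.

\emph{Step 3: connectedness.} Choose $z_0\in U$ and $j\in\mathcal L$ for which $k=\#L_j(z_0)\geq1$ is minimal. By the third property, $\#L_j(z)=k$ on an open disc $D\subset U$ around $z_0$. By the second property and minimality, $\#L_n(z)=k$ for all $z\in D$ and all $n>j$ in $\mathcal L$. The third property now shows that $L_n$ is locally constant on $D$, hence constant.

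Fix $\alpha\in L_n(z_0)$. The disc $D$ is covered by finitely many disjoint closed sets, one for each path of length $n$ with top $\alpha$. So a single path of length $n$ is $z$-strict for all $z\in D$. Letting $n\to\infty$, we obtain by compactness an infinite path that is $z$-strict for all $z\in D$. This contradicts Lemma~\ref{lem:corner}.
\end{proof}

\section{Rigidity}\label{sec:rigid}

We now turn to non-linear maps. The first lemma is the periodic case of the affine shadowing of \cite{GU23}.

\begin{lemma}\label{lem:shadow}
Assume (R1), and let $f$ be a $C^2$ GIET with the rotation number of $T$. Then $\omega_n=M^nv+O(1)$ for some $v$ in the expanding subspace of $M$.
\end{lemma}

\begin{proof}
By (B3) and \eqref{eq:rec}, the sequence $\partial\omega_n$ is bounded. Hence $\omega_n=x_n+O(1)$ with $x_n\in H$ and $x_{n+1}=Mx_n+O(1)$. Since $M|_H$ is hyperbolic, the contracting component of $x_n$ is bounded. If $x^u_n$ is the expanding component, then $v=\lim M^{-n}x^u_n$ exists and $x^u_n-M^nv=O(1)$.
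\end{proof}

\begin{lemma}\label{lem:bounded}
Assume (R1)--(R3). If a $C^2$ GIET $f$ is conjugate to $T$, then $(\omega_n)$ is bounded.
\end{lemma}

\begin{proof}
Suppose that $v\neq0$ in Lemma~\ref{lem:shadow}. By (R2) and the Jordan decomposition, $M^nv=n^a\theta^n(v'+o(1))$, where $a\geq0$ and $v'$ is an eigenvector with eigenvalue $\theta>1$. Below, $m$, $\delta$ and tightness refer to $v'$. By \eqref{eq:length} and \eqref{eq:tele}, uniformly over paths $\mathbf e$ of length $n$ with top $\alpha$,
\begin{align*}
\log\frac{|J(\mathbf e)|}{|J^{(n)}_\alpha|}&=n^a\theta^n\Big(\sum_{j=1}^n\theta^{-j}\langle v',p(e_{n-j})\rangle+o(1)\Big)\\
&=n^a\theta^n\Big(m_\alpha-\sum_{j=1}^n\theta^{-j}\delta(e_{n-j})+o(1)\Big).
\end{align*}
Compare $\mathbf e$ with a tight path having the same top, whose level has length at most one. For large $n$, we get $|J(\mathbf e)|\leq\exp(-\delta_0\theta^{n-1}/2)$ whenever $e_{n-1}$ is not tight. There are $O(\theta_1^n)$ levels of order $n$. By the Borel--Cantelli lemma, the infinite path of Lebesgue almost every point has only finitely many edges that are not tight.

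By (R3), each strongly connected component of the tight graph that contains an edge is a single cycle. So there are only countably many such infinite paths. As $f$ is conjugate to $T$, each of them codes at most one point. Thus a countable set has full Lebesgue measure, which is absurd.
\end{proof}

The next step is a standard cone argument for transfer operators.

\begin{lemma}\label{lem:decay}
Let $f$ be a $C^{2+\varepsilon}$ GIET with the rotation number of $T$ and zero mean non-linearity. If $(\omega_n)$ is bounded, then $V_n\to0$ exponentially.
\end{lemma}

\begin{proof}
Put $\eta_n=D\log Df_n$. Fix $\ell\geq1$, to be chosen below. For a function $G$ on $J^{(n)}$ and $x\in J^{(n+\ell)}$, let
\[
(\mathcal T_nG)(x)=\sum_iG(f_n^ix)\,Df_n^i(x),
\]
where $i\geq0$ runs over the times before the first return of $x$ to $J^{(n+\ell)}$. The operator $\mathcal T_n$ preserves integrals, and $\mathcal T_n\eta_n=\eta_{n+\ell}$. Let $\mathcal C_n(K)$ be the cone of positive functions $G$ on $J^{(n)}$ such that
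\[
|\log G(x)-\log G(y)|\leq K\big(|x-y|/|J^{(n)}|\big)^\varepsilon
\]
whenever $x$ and $y$ lie in the same $J^{(n)}_\alpha$.

Let $x,y\in J^{(n+\ell)}_\alpha$ and $\Delta=|x-y|/|J^{(n+\ell)}|$. By bounded distortion and Lemma~\ref{lem:geom}, we have $|f^jx-f^jy|\leq C\Delta|f^jJ^{(n+\ell)}_\alpha|$ along the tower. The levels are disjoint and $\eta_0$ is bounded, so
\[
|\log Df_n^i(x)-\log Df_n^i(y)|\leq C_1\Delta,\qquad\frac{|f_n^ix-f_n^iy|}{|J^{(n)}|}\leq C_1(1-c)^\ell\Delta,
\]
with $C_1$ independent of $n$ and $\ell$. Take $K=4C_1$, and choose $\ell$ with $(C_1(1-c)^\ell)^\varepsilon\leq1/4$. Then $\mathcal T_n\mathcal C_n(K)\subset\mathcal C_{n+\ell}(K/2)$.

The sum defining $\mathcal T_nG$ has boundedly many terms, its weights are bounded above and below, and it visits every $J^{(n)}_\beta$. Hence $\mathcal T_nG\asymp\sup G$ for $G\in\mathcal C_n(K)$. So there is $c_0>0$, independent of $n$ and $G$, such that $\mathcal T_nG\geq2c_0\overline G$, where $\overline G$ is the mean value of $\mathcal T_nG$ on $J^{(n+\ell)}$. Subtracting $c_0\overline G$ at most doubles differences of logarithms. Thus $\mathcal T_nG-c_0\overline G$ belongs to $\mathcal C_{n+\ell}(K)$, and its integral is $(1-c_0)\int G$.

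Since $\eta_0$ is piecewise $\varepsilon$-H\"older and has zero mean, we can write $\eta_0=G^+-G^-$ with $G^\pm\in\mathcal C_0(K)$ of equal integral, taking for $G^-$ a large constant. Apply the above operation to both functions. The same constant is subtracted from each. By induction, $\eta_{k\ell}$ is a difference of two positive functions, each with integral $(1-c_0)^k\int G^-$. Hence $V_{k\ell}\leq2(1-c_0)^k\int G^-$, and $V_n$ is non-increasing.
\end{proof}

\begin{proposition}\label{prop:smooth}
Assume (R1). Let $f$ and $\tilde f$ be $C^{2+\varepsilon}$ GIETs conjugate to $T$ via $h$ and $\tilde h$, with the same boundary and zero mean non-linearity. If $(\omega_n)$ and $(\tilde\omega_n)$ are bounded, then $\tilde h^{-1}\circ h$ is a $C^1$-diffeomorphism.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:decay}, \eqref{eq:rec} and (B3), there is $b<1$ such that $\tilde\omega_n-\omega_n=x_n+O(b^n)$, where $x_n\in H$ and $x_{n+1}=Mx_n+O(b^n)$. The sequence $x_n$ is bounded and $M|_H$ is hyperbolic. Solving the recursion backwards for the expanding component, and forwards for the contracting one, shows that $x_n\to0$ exponentially.

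Put $\phi=\log Df\circ h^{-1}$ and $\tilde\phi=\log D\tilde f\circ\tilde h^{-1}$. We have shown that the sums of $\tilde\phi-\phi$ along the towers of order $n$ are exponentially small. Every orbit segment of $T$ splits into complete passages through towers, with boundedly many passages of each order. So the Birkhoff sums of $\tilde\phi-\phi$ are bounded, and $\tilde\phi-\phi=\psi\circ T-\psi$ with $\psi\in C^0([0,1])$.

Call a non-atomic probability measure $\nu$ \emph{conformal} if $\nu(TB)=\int_Be^{\tilde\phi}\,d\nu$ for all Borel sets $B$. Both $\tilde h_*\mathrm{Leb}$ and a constant multiple of $e^\psi h_*\mathrm{Leb}$ are conformal.

We claim that there is only one conformal measure. The proof of Lemma~\ref{lem:geom} applies to any such $\nu$ in place of length, and gives $\nu(I^{(n)}_\alpha)\asymp\nu(I^{(n)})$. The measure of a level is therefore comparable to $\nu(I^{(n)})$ times the exponential of the Birkhoff sum of $\tilde\phi$ from the base up to that level. As the total mass is one, this determines the measure of every level up to a uniform factor. Hence any two conformal measures are equivalent, and the density of one with respect to the other is $T$-invariant. If this density were not constant, restricting to one of its superlevel sets would give a conformal measure not equivalent to them. This proves the claim.

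It follows that $\tilde h^{-1}(h(x))=\mathrm{const}\cdot\int_0^xe^{\psi(h(y))}\,dy$, which is a $C^1$-diffeomorphism.
\end{proof}

We are now ready to prove the main results.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume (c). Lemma~\ref{lem:bounded} and Proposition~\ref{prop:smooth} give the statement about pairs of GIETs. Taking $\tilde f=T$ gives (a), and clearly (a) implies (b).

Assume that (c) fails. By \eqref{eq:obstr}, it suffices to find arbitrarily small $\omega\in H$ such that $M^n\omega\not\to0$ and some $f\in\Aff(T,\omega)$ is conjugate to $T$.

If (R1) fails, let $\omega\neq0$ be the real part of a small eigenvector in $H\otimes\C$ with eigenvalue of modulus one. Then $\langle\omega,\lambda\rangle=0$, and $M^n\omega$ is bounded and does not tend to zero. Lemma~\ref{lem:geom} applies.

If (R2) fails, take $\omega=\omega_z$ with a small $z\neq0$ from Theorem~\ref{thm:complex}. The real and imaginary parts of $w$ are linearly independent, so $\|M^n\omega_z\|\asymp|\zeta|^n$.

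If (R3) fails, take $\omega=tv$ with small $t>0$ and use Proposition~\ref{prop:frozen}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:real}]
Distinct Galois conjugates of $\theta_1$ have distinct $k$-th powers for every $k\geq1$. Indeed, otherwise a Galois automorphism would produce an eigenvalue of $M$ different from $\theta_1$ and of the same modulus. In particular, a non-real conjugate $\zeta$ has no real power, because $\zeta^k\neq\bar\zeta^k$. Both $\zeta$ and $\zeta^{-1}$ are eigenvalues of $M|_H$, so (R1) or (R2) fails.

Now let $\theta_1$ be totally real of degree $2g$. The eigenvalues of $M|_H$ are then exactly the conjugates of $\theta_1$. They are real and different from $\pm1$, so (R1) and (R2) hold. They remain simple after doubling the period. Every eigenvector with eigenvalue greater than one is thus a multiple of a Galois conjugate of the positive right eigenvector, normalized to have coordinates in $\mathbb Q(\theta_1)$. It therefore satisfies the hypothesis of Lemma~\ref{lem:zero}, and (R3) holds.
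\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:holder}\,(1)]
Suppose that $v\neq0$ in Lemma~\ref{lem:shadow}. Then $\|\omega_n\|$ grows exponentially. For a suitable $\alpha$, one of the intervals $J^{(n)}_\alpha$ and $f_nJ^{(n)}_\alpha$ has length at most $C\exp(-\|\omega_n\|_\infty)$. Its image under $h$ has length $\asymp\theta_1^{-n}$, so $h$ is not H\"older. Hence $v=0$, and Proposition~\ref{prop:smooth} applies with $\tilde f=T$.
\end{proof}

\begin{remark}
The conjecture in \cite{MMY12} is stated for \emph{simple deformations}, that is, for GIETs which agree with $T$ near the endpoints of the intervals $I_\alpha$. Our counterexamples can be put in this form. Let $f$ be an AIET with zero boundary conjugate to $T$. Consider the $2d$ distinct points of $[0,1]$ that are endpoints of the intervals $J_\alpha$ or $f(J_\alpha)$. Choose a $C^\infty$-diffeomorphism $k$ which agrees with $h$ at these points and is affine near them. We want $k\circ f\circ k^{-1}$ to have slope one near each endpoint. This imposes $2d$ linear equations on the logarithms of the slopes of $k$. They form $\kappa$ cycles, and their compatibility condition is $\partial\omega=0$. So $f$ is smoothly conjugate to a $C^\infty$ simple deformation of $T$.
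\end{remark}

\begin{remark}
By Veech's construction \cite{Ve}, a power of any pseudo-Anosov map with orientable invariant foliations comes from a self-similar IET. For the Arnoux--Yoccoz map in genus $g$, the stretch factor has minimal polynomial $x^g-x^{g-1}-\dots-1$, which has at most two real roots. So for $g\geq3$ these IETs are not rigid.

On the other hand, the $5$-IET studied in \cite[Section 6]{FK} has $g=\kappa=2$ and $\theta_1+\theta_1^{-1}=4+\sqrt3$. Its stretch factor is totally real of degree four, so it is rigid. The boundaries of the AIETs $f_{t\omega}$ considered there run over all vectors with zero sum. Hence every $C^{2+\varepsilon}$ GIET with zero mean non-linearity that is conjugate to this IET is $C^1$-conjugate to some $f_{t\omega}$. The exponents and dimensions plotted in \cite{FK} therefore describe all these non-linear maps.
\end{remark}

\section{Example}\label{sec:example}

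In this section we prove parts (2) and (3) of Theorem~\ref{thm:holder}. Let $\A=\{\mathtt A,\mathtt B,\mathtt C,\mathtt D\}$ and
\[
\pi=\begin{pmatrix}\mathtt A&\mathtt B&\mathtt C&\mathtt D\\ \mathtt D&\mathtt C&\mathtt B&\mathtt A\end{pmatrix}.
\]
Here $g=2$ and $\kappa=1$, so every AIET has zero boundary. For $N\geq1$, consider the closed path at $\pi$ given by the top and bottom arrows
\[
\gamma_N=\mathrm{btbttbtbb}\;\mathrm t^8\,\mathrm b\,\mathrm t^{3N+1}.
\]
A top arrow appends the itinerary of the winner to that of the loser, and a bottom arrow prepends it. The pairs (winner, loser) of the first nine arrows are
\[
\mathtt{AD},\ \mathtt{CA},\ \mathtt{BC},\ \mathtt{CB},\ \mathtt{CA},\ \mathtt{BC},\ \mathtt{CB},\ \mathtt{AC},\ \mathtt{AB}.
\]
These arrows lead back to $\pi$, with itineraries $\mathtt{ACBC}$, $\mathtt{ACBCBBCBBCBC}$, $\mathtt{ACBCBBCBC}$ and $\mathtt{AD}$. Next, $\mathtt D$ beats $\mathtt A,\mathtt B,\mathtt C$ cyclically for eight steps, $\mathtt C$ beats $\mathtt D$, and $\mathtt D$ beats $\mathtt C$. Finally, $\mathtt D$ wins $N$ full cycles. The substitution is
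\begin{align*}
\sigma_N(\mathtt A)&=\mathtt{ACBC}\,(\mathtt{AD})^3\,W^N,&\sigma_N(\mathtt B)&=\mathtt{ACBCBBCBBCBC}\,(\mathtt{AD})^3\,W^N,\\
\sigma_N(\mathtt C)&=\mathtt{ACBCBBCBC}\,(\mathtt{AD})^2\,W^{N+1},&\sigma_N(\mathtt D)&=W=\mathtt{ACBCBBCBC}\,(\mathtt{AD})^3,
\end{align*}
and its matrix is
\[
M_N=\begin{pmatrix}4&1&2&3\\4&6&5&3\\7&8&8&5\\4&4&4&3\end{pmatrix}+N\begin{pmatrix}4&4&4&3\\4&4&4&3\\4&4&4&3\\0&0&0&0\end{pmatrix}.
\]
Let $T_N$ be the corresponding self-similar IET. The matrix $M_N$ preserves the plane of row vectors $(a,a,a,b)$, and acts on it with trace $12N+18$ and determinant one. Geometrically, $T_N$ is a section of a linear flow on a surface tiled by three squares. Let $\tau$ be the golden ratio, so that $\tau^2=\tau+1$. Then
\[
v=(\tau^2,-\tau,-1,0)\quad\text{satisfies}\quad M_Nv=\tau^2v\quad\text{for every }N.
\]
So the characteristic polynomial of $M_N$ is $(x^2-3x+1)(x^2-(12N+18)x+1)$. Hence $T_N$ is of hyperbolic periodic type, and $\theta_1<12N+18$.

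We claim that $m=(\tau^3,\tau,\tau,\tau)$ solves \eqref{eq:bellman} with $\theta=\tau^2$. Define the \emph{height} of a position in a word as the sum of $v$ over the preceding letters. Its \emph{value} is its height plus the coordinate of $m$ at its letter. The sum of $v$ over $W$ is zero.

The four words $\sigma_N(\cdot)$ all begin with $\mathtt{ACBC}$. These positions have heights $0,\tau^2,\tau,0$ and values $\tau^3,\tau^3,2\tau,\tau$. In $W$, the remaining positions have negative height, except for the last letter $\mathtt D$, which has height $0$. So the maximal value in $W$ is $\tau^3=\theta m_{\mathtt D}$, and it is attained exactly at the first two positions.

The same holds for $\sigma_N(\mathtt B)$ and $\sigma_N(\mathtt C)$. In these words, the positions from the fifth one up to the first appended copy of $W$ have negative height, and the copies of $W$ start at the heights $-\tau^3$ and $-\tau^2$ respectively.

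In $\sigma_N(\mathtt A)$, the positions before $W^N$ have value at most $2\tau^3=\tau^4+\tau$, and each copy of $W$ starts at height $\tau^4$. So the maximal value is $\tau^4+\tau^3=\theta m_{\mathtt A}$, attained exactly at the first two positions of each copy. This proves the claim, and shows that
\[
Q=\begin{pmatrix}N&0&N&0\\1&0&1&0\\1&0&1&0\\1&0&1&0\end{pmatrix},\qquad uQ=(N+1)u\quad\text{for }u=(1,0,1,0).
\]
Thus $h_{top}(X(v))=\log(N+1)$, and $T_N$ is not rigid, although its stretch factor is totally real. By Proposition~\ref{prop:frozen}, for every $t>0$ there is an AIET in $\Aff(T_N,tv)$ conjugate to $T_N$ with
\[
\Hol(h)=0\quad\text{and}\quad\Hol(h^{-1})>\frac{\log(N+1)}{\log(12N+18)}.
\]
The right-hand side tends to one as $N\to\infty$, which proves (2).

To prove (3), let $T$ be an IET with rotation number $\gamma_1\gamma_2\gamma_3\ldots$, which exists because this path is $\infty$-complete \cite{Yo}. Its levels are labeled by paths in which $e_k$ is an edge of $\sigma_{k+1}$. The data $v$, $\theta$, $m$, $u$ and $\delta_0$ do not depend on $N$. So \eqref{eq:tele} still holds, and we can repeat the construction of Proposition~\ref{prop:frozen}, with $Q_k$ built from $\sigma_{k+1}$ and with $\rho^n$ replaced by $\prod_{k<n}(k+2)=(n+1)!$.

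Since $\|M_{k+1}\|\leq C(k+2)$, the increments $u_{n,j+1}-u_{n,j}$ again have norm at most $C^{j+1}e^{-t\delta_0\theta^j}$. We obtain a conjugate AIET for which each level of order $n$ has $\nu$-measure at most $C/(n+1)!$.

The length vectors of $T$ satisfy $\lambda^{(n)}=\lambda^{(n+1)}M_{n+1}$, and the entries of $M_{n+1}$ lie between $1$ and $C(n+1)$. So each level of order $n$ has length at least $l_n=C^{-n-1}/(n+1)!$, for a suitable $C>1$. An interval with length in $[l_{n+1},l_n)$ meets at most two levels of order $n$. Its measure is therefore $O(1/(n+1)!)$, which is $O(l_{n+1}^a)$ for every $a<1$. Hence $h^{-1}$ is $a$-H\"older for every $a<1$. Finally, a level whose last edge is not tight has measure at most $Ce^{-t\delta_0\theta^{n-1}}$ and length at least $l_n$. So $h$ is not H\"older, and the proof of Theorem~\ref{thm:holder} is complete. \qed

\end{document}
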